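\documentclass[12pt]{article}
\usepackage{amsmath,amsthm,amssymb}
\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{proposition}[theorem]{Proposition}
\newcommand{\C}{\mathbb C}
\newcommand{\D}{\mathbb D}
\newcommand{\B}{\mathcal B}
\newcommand{\T}{\mathcal T}
\newcommand{\Eone}{\mathcal E^1}
\newcommand{\Lel}{\mathcal L}
\newcommand{\m}{\mathfrak m}
\newcommand{\eps}{\varepsilon}
\newcommand{\MA}{\operatorname{MA}}
\newcommand{\Capa}{\operatorname{Cap}}
\newcommand{\dist}{\operatorname{dist}}
\newcommand{\re}{\operatorname{Re}}

\title{Compactness and extremals in the Trudinger--Moser inequality
for the complex Monge--Amp\`ere energy}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
Let $\Omega\subset\C^n$, $n\ge2$, be a bounded domain that is convex, or
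pseudoconvex with $C^1$ boundary. We study the critical functional
$J(u)=\int_\Omega(e^{2n|u|^{1+1/n}}-1)\,dV$ on plurisubharmonic functions with
zero boundary values and Monge--Amp\`ere energy at most one. We prove that $J$
is continuous in $L^1$ except along sequences that are, up to a remainder of
vanishing energy, truncated pluricomplex Green functions concentrating at an
interior point. We compute the largest possible jump of $J$ and prove that $J$
attains its supremum. This extends to every complex dimension the planar
theorems of Lions, Adimurthi--Tintarev, Carleson--Chang and Flucher. We also
identify the blow-up limit of the extremal solutions of the Monge--Amp\`ere
mean field equation.

\medskip\noindent\emph{2020 MSC:} Primary 32W20, 46E35; Secondary 32U20, 32U35, 35B44.
\end{abstract}

\section{Introduction}

This paper determines how compactness is lost in the Trudinger--Moser
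inequality for the complex Monge--Amp\`ere operator, and shows that the
inequality has extremal functions.

In the plane both questions are settled. Moser \cite{Mo} proved that
$\int_\Omega(e^{4\pi u^2}-1)$ is bounded on the unit ball of $H^1_0(\Omega)$.
Lions \cite{Li} showed that weak continuity can fail only when all the energy
concentrates at one point. Adimurthi and Tintarev \cite{AT} identified the
exceptional sequences as translated Moser functions, up to a remainder that
vanishes in $H^1$. Carleson and Chang \cite{CC} for the disk, and Flucher
\cite{Fl} in general, found the highest level such sequences can reach and
showed that the supremum lies above it, so that it is attained.

Now let $\Omega\subset\C^n$ be a bounded hyperconvex domain. We write psh for
plurisubharmonic, $|K|$ for Lebesgue measure, and
$dd^c=\frac i\pi\partial\bar\partial$, $\MA(u)=(dd^cu)^n$, so that
$\MA(\log|z|)=\delta_0$. Cegrell's class $\Eone$ consists of the nonpositive
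psh functions with zero boundary values, in a generalized sense, and finite
energy
\[
I(u)=\int_\Omega(-u)\,\MA(u).
\]
With $q=1+\frac1n$, put
\begin{equation}\label{J}
J(u)=\int_\Omega\big(e^{2n|u|^{q}}-1\big)\,dV,\qquad
\B=\{u\in\Eone: I(u)\le1\}.
\end{equation}
For $n=1$ this is Moser's functional after a change of normalization.

Boundedness of $J$ with $2n$ replaced by any smaller number goes back to
\cite{ACKPZ} and to Berman and Berndtsson \cite{BB1}; see also \cite{WWZ}.
The critical inequality $\sup_\B J<\infty$ was proved in \cite{BB2} for
circularly symmetric functions in the ball, by reduction to the radial case.
Deng, Wang, Wang and Zhou \cite{DWWZ} have recently proved it without symmetry
on smooth strictly pseudoconvex domains. To our knowledge, for $n\ge2$ neither
the failure of compactness nor the existence of extremals has been treated
beyond what follows from the radial case.

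The planar methods do not carry over. There is no Hilbert structure to support
a profile decomposition, and Schwarz symmetrization does not preserve
plurisubharmonicity. There are also two new phenomena. First, a small polydisk
with radii $e^{-t_j}$ has volume about $e^{-2\sum t_j}$ and capacity about
$1/\prod t_j$. Hence polydisks with $t_j=T+O(\sqrt T)$ compete with balls,
although their eccentricity is unbounded. Second, the pluricomplex Green
function need not be asymptotically radial at its pole, so joining it to a
bubble costs energy.

Let $G_a$ be the pluricomplex Green function of $\Omega$ with pole $a$. The
\emph{Moser functions} of $\Omega$ are
\[
\m_{a,T}=T^{-\frac1{n+1}}\max(G_a,-T),\qquad a\in\Omega,\ T>0.
\]
They have energy one. As $T\to\infty$ they tend to $0$ in $L^1$, while
$J(\m_{a,T})$ stays away from $0$. Let $\rho(K)$ be the transfinite diameter
of a compact set $K\subset\C^n$, normalized so that a ball of radius $r$ has
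$\rho=r$. Set
\begin{equation}\label{r}
r_\Omega(a)=\lim_{t\to\infty}e^t\rho(\{G_a\le-t\}),\qquad
\kappa_n=\frac{\pi^n}{n!}\,e^{1+\frac12+\dots+\frac1n}.
\end{equation}
For $n=1$, $r_\Omega$ is the harmonic radius and $\kappa_1=\pi e$.

We call a bounded hyperconvex domain \emph{admissible} if for every
$a\in\partial\Omega$ there is a unit vector $\nu$ such that
\begin{equation}\label{adm}
\limsup_{\Omega\ni z\to a}\frac{\re\langle z-a,\nu\rangle}{|z-a|}\le0 .
\end{equation}
Bounded convex domains are admissible, and so are bounded pseudoconvex domains
with $C^1$ boundary \cite{KR}. Condition \eqref{adm} serves only to exclude
concentration at the boundary; we do not know whether it can be dropped.
Throughout, $n\ge2$. Our main results are the following two theorems.

\begin{theorem}\label{main1}
Let $\Omega$ be admissible. Suppose that $u_k\in\B$, $u_k\to u$ in
$L^1(\Omega)$, and $\liminf J(u_k)>J(u)$. Then $u=0$, and along a subsequence
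there are $a_k\to a\in\Omega$, $T_k\to\infty$ and $\theta_k\to1$ such that,
with $\m_k=\m_{a_k,T_k}$,
\begin{equation}\label{close}
u_k\le\theta_k\m_k,\qquad
\int_\Omega(\theta_k\m_k-u_k)\,(dd^cu_k)^j\wedge(dd^c\m_k)^{n-j}\to0
\quad(0\le j\le n).
\end{equation}
Moreover $\lim J(u_k)\le\kappa_n\,r_\Omega(a)^{2n}$.
\end{theorem}

For $n=1$, \eqref{close} gives $\|\nabla(u_k-\m_k)\|_2\to0$, which is the
conclusion of \cite{AT}.

\begin{theorem}\label{main2}
Let $\Omega$ be admissible. Then $r_\Omega$ attains its maximum in $\Omega$, and
\begin{equation}\label{gap}
\max\big\{\limsup J(u_k):\ u_k\in\B,\ u_k\to0\text{ in }L^1\big\}
=\kappa_n\max_\Omega r_\Omega^{2n}<\sup_\B J .
\end{equation}
The supremum of $J$ on $\B$ is attained, and every maximizing sequence has a
subsequence converging in $L^1$ to a maximizer.
\end{theorem}

The same analysis applies to the logarithmic form of the inequality. Put
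\[
Q(v)=e^{-2I(v)}\int_\Omega e^{-2(n+1)v}\,dV,
\]
and let $\T\subset\Eone$ be the set of psh functions that are continuous on
$\bar\Omega$, vanish on $\partial\Omega$ and have finite Monge--Amp\`ere mass.

\begin{corollary}\label{mf}
Let $\Omega$ be admissible. Then
$\sup_{\Eone}Q\ge\kappa_n\max r_\Omega^{2n}$, and the supremum is attained if
this inequality is strict. If $v_k\in\T$ is a maximizing sequence with
$I(v_k)\to\infty$ and $\int\MA(v_k)\le1$, then a subsequence converges in
$L^1$ to $G_a$, where $a\in\Omega$ is a maximum point of $r_\Omega$.
\end{corollary}

Berman and Berndtsson \cite{BB1} solve the mean field equation
\[
\MA(v)=\theta\,\frac{e^{-2(n+1)v}\,dV}{\int_\Omega e^{-2(n+1)v}\,dV},
\qquad \theta<1,
\]
by maximizing $e^{-2I(v)/\theta}\int e^{-2(n+1)v}$. As $\theta\uparrow1$ their
solutions form a maximizing family for $Q$. They describe its blow-up under
the assumption that no blow-up point lies on $\partial\Omega$, and conjecture
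that the limit is a Green function. Corollary~\ref{mf} removes the assumption,
confirms the conjecture and locates the pole. The identification of an
interior limit is closely related to Rashkovskii's description \cite{Ra} of
the singularities with minimal log canonical threshold, which we do not use.

The proofs have three ingredients. The first is a monotone functional $\Phi$
that compares the energy of $v$ in $\Omega$ with the energy of its largest
minorant of logarithmic growth; such subextensions were studied in
\cite{CKZ}. The second is Berman's determinantal inequality \cite{Be}, which
bounds the covariance matrix of a nearly extremal sublevel set. The third is a
gluing of a bubble to $G_a$ that loses $O(1/T)$ at height $T$. As in
\cite{CC,Fl}, the region away from the bubble produces a gain. Here the gain
has order $T^{-1/n}$, and it exceeds the loss because $n\ge2$.

Section~2 introduces $\Phi$ and states the concentration result,
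Theorem~\ref{conc}. Section~3 proves it, and then proves the results above.
Appendix~A collects the pluripotential theory we use. Appendix~B contains
estimates for the distribution function of an element of $\B$. These also give
$\sup_\B J<\infty$, which we do not claim as new.

\section{Concentration in $\Eone$}

We use the notation of Appendix~A: the classes $\Lel$ and $\Lel^+$, the energy
$E$ on $\Lel^+$, the envelopes $P_Kf$ and $V_K=P_K0$, and
$\rho(K)=e^{-qE(V_K)}$. We also write
\[
P=P_{\bar\Omega},\qquad g_{a,t}=\max(G_a,-t),\qquad
R=3\sqrt{2n}\,(1+\operatorname{diam}\Omega).
\]

\begin{lemma}\label{comp}
Let $K$ be compact and not pluripolar, and let $v\le w$ be continuous on $K$.
Assume that $U=\{z\in K:v<w\}$ is open in $\C^n$ and that $v,w$ are psh in
$U$. Then
\[
E(P_Kw)-E(P_Kv)\le\frac1{n+1}\sum_{j=0}^n
\int_U(w-v)\,(dd^cv)^j\wedge(dd^cw)^{n-j}.
\]
\end{lemma}

\begin{proof}
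We may assume that the right side is finite. Put $v_s=w+s(v-w)$ and
$\phi_s=P_Kv_s$, and let $0\le s<s'\le1$. The measure $\MA(\phi_{s'})$ is
carried by $K\cap\{\phi_{s'}=v_{s'}\}$, and $\phi_s\le v_s$ almost everywhere
for this measure. By \eqref{concave},
\[
E(\phi_s)-E(\phi_{s'})\le\int(\phi_s-\phi_{s'})\MA(\phi_{s'})
\le(s'-s)\int_U(w-v)\MA(\phi_{s'}).
\]
In $U$ the functions $\phi_{s'}\le v_{s'}$ are bounded and psh, so
\eqref{contact} gives $\MA(\phi_{s'})\le\MA(v_{s'})$ there. Sum over a
partition of $[0,1]$ and let its mesh tend to zero. We obtain the bound
$\int_0^1\int_U(w-v)\MA(v_s)\,ds$, which equals the right side.
\end{proof}

For $v\in\T$ define
\[
\Phi(v)=E(Pv)+\frac{I(v)}{n+1}.
\]

\begin{corollary}\label{mono}
{\rm(i)} If $v\le w$ in $\T$, then $\Phi(v)\ge\Phi(w)$. Moreover,
\begin{equation}\label{QPhi}
Q(v)\le\kappa_ne^{-2(n+1)\Phi(v)} .
\end{equation}
{\rm(ii)} Let $f\le0$ be continuous on a compact set $K$. Assume that
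$U=\{f<0\}$ is open in $\C^n$, that $f$ is psh in $U$, and that
$\int_U(-f)\MA(f)\le A$. Then for $t>0$,
\begin{equation}\label{decay}
\rho(\{f\le-t\})\le\rho(K)\exp\big(-t^qA^{-1/n}\big).
\end{equation}
\end{corollary}

\begin{proof}
(i) The monotonicity is Lemma~\ref{comp} combined with \eqref{Idiff}. Since
$Pv\le v$ in $\Omega$, \eqref{QPhi} follows from \eqref{DT} applied to $Pv$.

(ii) We may assume that $A>0$ and that $K'=\{f\le-t\}$ is not pluripolar. For
$s>0$ we have $P_K(sf)\le V_{K'}-st$. Lemma~\ref{comp} with $v=sf$ and $w=0$
gives
\[
E(V_{K'})\ge E(V_K)+st-\frac{s^{n+1}A}{n+1}.
\]
Take $s=(t/A)^{1/n}$.
\end{proof}

The next lemma controls the cost of fitting a global function under the
boundary values on $\partial\Omega$.

\begin{lemma}\label{flat}
Let $0<b<T$, and let $\psi\in\Lel^+$ satisfy $\psi\ge0$ in $\C^n$ and
$\psi\le T+b$ on $\bar\Omega$. Put $\beta=\int\psi\,\MA(\psi)$ and
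\[
\psi'=\max\big((1-b/T)\psi,\ \psi-b\big).
\]
Then $\psi'\in\Lel^+$, $\psi'\le\psi$, $\psi'\le T$ on $\bar\Omega$, and
\[
E(\psi')\ge E(\psi)-\frac{2b\beta+nb^2}{T}.
\]
\end{lemma}

\begin{proof}
Only the last assertion needs proof. Let $\eta=b/T$, so that
$\psi-\psi'=\min(\eta\psi,b)$. On the open set $\{\psi<T\}$ we have
$\MA(\psi')=(1-\eta)^n\MA(\psi)$, and $\MA(\psi)$ gives this set mass at least
$1-\beta/T$. Since $\MA(\psi')$ is a probability measure, it gives the
complement mass at most $n\eta+\beta/T$. By \eqref{concave},
\[
E(\psi)-E(\psi')\le\int(\psi-\psi')\MA(\psi')
\le\eta\beta+b\,(n\eta+\beta/T).\qedhere
\]
\end{proof}

\begin{lemma}\label{robin}
For $a\in\Omega$ the limit in \eqref{r} exists, and
$\dist(a,\partial\Omega)\le r_\Omega(a)\le\rho(\bar\Omega)$. As $t\to\infty$,
$\Phi(g_{a,t})$ increases to $\Phi_a:=-q^{-1}\log r_\Omega(a)$.
\end{lemma}

\begin{proof}
Let $\delta=\dist(a,\partial\Omega)$, $b=\frac12\log(1+R^2/\delta^2)$, $t>b$,
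$D_t=\{G_a\le-t\}$ and $\psi=V_{D_t}$. By \eqref{green}, $D_t$ contains the
ball $B(a,\delta e^{-t})$. Hence $\psi\le t+b$ on $\bar\Omega$. Apply
Lemma~\ref{flat} with $T=t$; here $\beta=0$. The function $\psi'-t$ is
nonpositive on $\bar\Omega$ and at most $-t$ on $\{G_a<-t\}$. Using
\eqref{maximal} at the levels $t'>t$ and letting $t'\downarrow t$, we get
$\psi'-t\le g_{a,t}$. Thus
\[
\psi'-t\le Pg_{a,t}\le\psi-t .
\]
Since $I(g_{a,t})=t$, it follows that
\[
\Phi(g_{a,t})=E(\psi)-t/q+O(1/t)=-q^{-1}\log\big(e^t\rho(D_t)\big)+O(1/t).
\]
By Corollary~\ref{mono}, the left side is nondecreasing in $t$ and at least
$\Phi(0)=-q^{-1}\log\rho(\bar\Omega)$. Finally, $e^t\rho(D_t)\ge\delta$.
\end{proof}

By \eqref{decay} and \eqref{vol}, a function $v\in\T$ with $I(v)\le T$
satisfies $|\{v\le-T\}|\le Ce^{-2nT}$. The following theorem describes the
functions for which this bound is sharp up to a constant factor.

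\begin{theorem}\label{conc}
Let $\Omega$ be admissible. Let $v_k\in\T$, $T_k\to\infty$ and $c>0$ satisfy
\begin{equation}\label{hyp}
I(v_k)\le T_k,\qquad |\{v_k\le-T_k\}|\ge c\,e^{-2nT_k}.
\end{equation}
Then along a subsequence there are $a_k\to a\in\Omega$ and $\theta_k\to1$ such
that
\[
v_k\le\theta_k\,g_{a_k,T_k},\qquad
\limsup Q(v_k)\le\kappa_n\,r_\Omega(a)^{2n}.
\]
\end{theorem}

\section{Proofs of Theorem~\ref{conc} and of the main results}

Theorem~\ref{conc} rests on three lemmas. The first is a Remez-type inequality
of a known kind (compare \cite{Br}). Dilations of a polydisk are taken about
its center.

\begin{lemma}\label{remez}
Let $\Pi$ be a closed polydisk, let $t\ge1$, and let $h\le0$ be psh in the
interior of $e^t\Pi$. If $h\le-1$ on a subset of $\Pi$ of measure at least
$c'|\Pi|$, then
\[
\max_\Pi h\le-\Big(1+\frac{C_n}{c't}\Big)^{-1}.
\]
\end{lemma}

\begin{proof}
The function $M(s)=\max_{e^s\Pi}h$ is convex and nonpositive for $s<t$. Hence
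$M(\frac12)-M(0)\le|M(0)|/(2t)$. The psh functions $g\le1$ on $e^{1/2}\D^n$
with $\max_{\bar\D^n}g=0$ form a bounded subset of $L^1(\D^n)$. After a linear
change of variables this gives
\[
\frac1{|\Pi|}\int_\Pi(M(0)-h)\,dV\le C_n\big(M(\tfrac12)-M(0)\big)
\le\frac{C_n|M(0)|}{t}.
\]
The left side is at least $c'(1-|M(0)|)$, and the assertion follows.
\end{proof}

In the next two lemmas we assume \eqref{hyp} and write $K_k=\{v_k\le-T_k\}$,
a compact subset of $\Omega$. Constants do not depend on $k$.

\begin{lemma}\label{shape}
There are closed polydisks $\Pi_k$, in suitable unitary coordinates centered
at the barycenter $a_k$ of $K_k$, and numbers $\eps_k\to0$ and $c'>0$, such
that $K_k'=K_k\cap\Pi_k$ satisfies
\begin{equation}\label{Kprime}
|K_k'|\ge\tfrac c2\,e^{-2nT_k},\qquad |K_k'|\ge c'|\Pi_k|,
\end{equation}
and
\begin{equation}\label{round}
\bar B\big(a_k,Re^{-(1+\eps_k)T_k}\big)\subset\Pi_k\subset
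\bar B\big(a_k,Re^{-(1-\eps_k)T_k}\big).
\end{equation}
\end{lemma}

\begin{proof}
We omit the index $k$. Let $\Sigma$ be the Hermitian covariance matrix of
normalized Lebesgue measure on $K$. By \eqref{decay},
$\rho(K)\le\rho(\bar\Omega)e^{-T}$. So \eqref{cov} and \eqref{hyp} give
\[
\det\Sigma\le C\,|K|^{-(n+1)}e^{-2n(n+2)T}\le Ce^{-2nT}.
\]
Choose unitary coordinates $\zeta$ centered at $a$ in which
$\Sigma=\operatorname{diag}(\sigma_1^2,\dots,\sigma_n^2)$, and put
\[
\Pi=\{|\zeta_j|\le\sqrt{2n}\,\sigma_j,\ 1\le j\le n\}.
\]
Chebyshev's inequality gives $|K'|\ge|K|/2$. Also
$|\Pi|=(2n\pi)^n\det\Sigma\le Ce^{-2nT}$. This proves \eqref{Kprime}.

Write $\sqrt{2n}\,\sigma_j=Re^{-t_j}$. By the choice of $R$ we have $t_j\ge1$,
and the polydisk $\Delta=\{|\zeta_j|<R\}$ contains $\bar\Omega$. Since $|\Pi|$
is comparable to $e^{-2nT}$,
\begin{equation}\label{AM}
t_1+\dots+t_n=nT+O(1).
\end{equation}
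Let $h$ be the relative extremal function of $K'$ in $\Delta$. By
Lemma~\ref{remez}, $h\le-\theta$ on $\Pi$, where
$\theta=(1+C/\min_jt_j)^{-1}$. Hence $h\le\theta h_\Pi$, where $h_\Pi$ is the
relative extremal function of $\Pi$ in $\Delta$. On the other hand, $v/T$ lies
below the relative extremal function of $K'$ in $\Omega$. By \eqref{cap} and
the monotonicity of the energy,
\[
\frac{\theta^{n+1}}{t_1\cdots t_n}\le\Capa(K',\Delta)\le\Capa(K',\Omega)
\le I(v/T)\le T^{-n}.
\]
Thus $\prod_j(t_j/T)\ge\theta^{n+1}$. Since $\theta$ is bounded away from zero,
this and \eqref{AM} show that each $t_j/T$ is bounded away from zero.
Therefore $\theta\to1$. Every limit point of $(t_j/T)_j$ now has arithmetic
mean one and geometric mean at least one. So $t_j/T\to1$ for each $j$, which
gives \eqref{round}.
\end{proof}

Since $K_k'\subset\Omega\cap\Pi_k$, all limit points of $(a_k)$ lie in
$\bar\Omega$.

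\begin{lemma}\label{bdry}
If $\Omega$ is admissible, no limit point of $(a_k)$ lies on $\partial\Omega$.
\end{lemma}

\begin{proof}
Suppose that $a_k\to a\in\partial\Omega$ along a subsequence. Choose
coordinates $z=(z',z_n)$ in which $a=0$ and $\nu=(0,\dots,0,1)$. Fix $\eps>0$.
By \eqref{adm} there is $r\in(0,1)$ with $\re z_n\le\eps r$ on
$\Omega\cap B(0,r)$. Put $t=\log(2R/r)$ and
\[
w_k=\max\Big(v_k,\ -T_k,\ \frac1{1-\eps_k}\log\frac{|z-a_k|}{R}\Big).
\]
Then $w_k\in\T$ and $I(w_k)\le T_k$. By \eqref{round}, $w_k=-T_k$ on $K_k'$.
For large $k$,
\[
S_k:=\{w_k\le-t\}\subset\Omega\cap\bar B\big(a_k,Re^{-(1-\eps_k)t}\big)
\subset\Omega\cap B(0,r).
\]
The function $m(s)=\MA(w_k)(\{w_k<-s\})$ is nonincreasing, vanishes for
$s\ge T_k$, and has integral at most $T_k$. Hence, by \eqref{layers},
\begin{equation}\label{rest}
\int_{\{w_k<-t\}}(-w_k-t)\MA(w_k)=\int_t^{T_k}m(s)\,ds\le T_k-t.
\end{equation}

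The map
\[
F(z)=\Big(\frac{z'}r,\ \frac{z_n}{2\eps r-z_n}\Big)
\]
is holomorphic and injective on $\{\re z_n<2\eps r\}$, and
$F(S_k)\subset\bar\D^n$. The integral in \eqref{rest} is invariant under
biholomorphic maps. Apply \eqref{decay} to $(w_k+t)\circ F^{-1}$ on $F(S_k)$,
at the level $T_k-t$, and then use \eqref{vol}. This gives
\[
|F(K_k')|\le\kappa_n\rho(\bar\D^n)^{2n}e^{-2n(T_k-t)}
=C_n(2R/r)^{2n}e^{-2nT_k}.
\]
The sets $K_k'$ shrink to $0$, where the real Jacobian of $F$ equals
$(2\eps)^{-2}r^{-2n}$. So \eqref{Kprime} yields, as $k\to\infty$,
\[
\tfrac c2\,(2\eps)^{-2}\le C_n(2R)^{2n}.
\]
This is false for small $\eps$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{conc}]
By Lemma~\ref{bdry} we may assume that $a_k\to a\in\Omega$. Then
$e^{T_k/2}\Pi_k\subset\Omega$ for large $k$. Lemma~\ref{remez}, applied to
$v_k/T_k$, gives $v_k\le-\theta_k'T_k$ on $\Pi_k$ with $\theta'_k\to1$. By
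\eqref{green} and \eqref{round}, $\Pi_k$ contains
$\{G_{a_k}\le-(1+\eps_k)T_k\}$. Hence \eqref{maximal} gives
\[
v_k\le\theta_k\,g_{a_k,(1+\eps_k)T_k}\le\theta_k\,g_{a_k,T_k},
\qquad \theta_k=\theta_k'/(1+\eps_k).
\]

Fix $t>0$. For large $k$ we have $v_k\le\theta_kg_{a_k,t}$, and therefore
\[
\Phi(v_k)\ge\Phi(\theta_kg_{a_k,t})
=E\big(P(\theta_kg_{a_k,t})\big)+\frac{\theta_k^{n+1}t}{n+1}.
\]
The functions $\theta_kg_{a_k,t}$ converge to $g_{a,t}$ uniformly on
$\bar\Omega$, and $E\circ P$ is $1$-Lipschitz for the uniform norm. So
$\liminf\Phi(v_k)\ge\Phi(g_{a,t})$. Let $t\to\infty$ and apply
Lemma~\ref{robin} and \eqref{QPhi}.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{main1}]
By monotone approximation we can replace $u_k$ by a majorant in $\T\cap\B$,
changing $J(u_k)$ by at most $1/k$ and $u_k$ by at most $1/k$ in $L^1$. The
inequality $u_k\le\theta_k\m_k$ passes from the majorant to $u_k$. By
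\eqref{Idiff} it implies the rest of \eqref{close}, because
$I(u_k)-I(\theta_k\m_k)\le1-\theta_k^{n+1}$. So we assume that $u_k\in\T$, and
also that $J(u_k)\to J(u)+\omega$ with $\omega>0$.

Let $d_k$ and $\mu_k$ be the function and the measure associated with $u_k$ in
Appendix~B. For each $L$, dominated convergence gives
\[
\mu_k((0,L])=J\big(\max(u_k,-L^{1/q})\big)\to
J\big(\max(u,-L^{1/q})\big)\le J(u).
\]
Hence $\liminf\mu_k((L,\infty))\ge\omega$ for every $L$. Fix $M\ge1$ with
$C_2e^{-M}<\omega/2$. By \eqref{tail} there are $T_k\to\infty$ with
$d_k(T_k)\le M$. For any $M'\ge M$ and $L=C_1M'$, Proposition~\ref{levels}
then gives, for large $k$,
\begin{equation}\label{tight}
\mu_k\big((L,\infty)\setminus[T_k-L,T_k+L]\big)\le C_2e^{-M'} .
\end{equation}

We show that $u=0$. Fix $t>0$ and let $A_k=I(\max(u_k,-t))$. Inequality
\eqref{two} with $t_1=t$ and $t_2=T_k^{1/q}$ gives
\[
(T_k^{1/q}-t)^q(1-A_k)^{-1/n}\le T_k+M,
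\]
so $A_k\to0$. The same inequality with $t_1=t_2=t$ gives
$|\{u_k\le-t\}|\to0$. Thus $u=0$ and $\omega=\lim J(u_k)$.

Put $v_k=T_k^{1/(n+1)}u_k$. Then $\{v_k\le-T_k\}=\{|u_k|^q\ge T_k\}$, so
$d_k(T_k)\le M$ gives \eqref{hyp}. By Theorem~\ref{conc},
$u_k\le\theta_k\m_{a_k,T_k}$ along a subsequence, with $a_k\to a\in\Omega$.

Finally, use \eqref{QJ} with $S=T_k$. For fixed $L$, its integrand tends to
$1$ uniformly on $[T_k-L,T_k+L]$. Since $I(v_k)\le T_k$,
\[
\mu_k([T_k-L,T_k+L])\le(1+o(1))\,Q(v_k).
\]
By \eqref{tight} and Theorem~\ref{conc},
$\omega\le\kappa_nr_\Omega(a)^{2n}+C_2e^{-M'}$. Let $M'\to\infty$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{main2}]
Fix $a\in\Omega$. Let $\delta=\dist(a,\partial\Omega)$,
$b=\frac12\log(1+R^2/\delta^2)$, and let $T$ be large. In the construction
below, constants may depend on $a$ but not on $T$. Consider the bubble
\[
\psi(z)=\tfrac12\log\big(1+e^{2T}|z-a|^2/\delta^2\big).
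\]
It satisfies the hypotheses of Lemma~\ref{flat}, with $\beta$ depending only
on $n$. By \eqref{green}, $\psi-T\ge g_{a,T}$ in $\Omega$. Define
\[
v_T=\max(g_{a,T},\ \psi'-T).
\]
Then $v_T\in\T$, $g_{a,T}\le v_T\le\psi-T$ in $\Omega$, and
$Pv_T\ge\psi'-T$. By Corollary~\ref{mono} and Lemma~\ref{robin},
$\Phi(v_T)\le\Phi(g_{a,T})\le\Phi_a$. With Lemma~\ref{flat} this gives
\[
I(v_T)=(n+1)\big(\Phi(v_T)-E(Pv_T)\big)
\le(n+1)\big(\Phi_a-E(\psi-T)+C/T\big)=:S.
\]
By \eqref{scale}, $S=T+O(1)$. Put $u_T=S^{-1/(n+1)}v_T\in\B$. Since
$|v_T|\le|G_a|$, we have $u_T\to0$ in $L^1$.

Equality holds in \eqref{DT} for $\psi-T$. The ball $B'=B(a,\delta e^{-T/2})$
carries all but a fraction $O(e^{-T})$ of the integral in \eqref{DT}. Hence
\begin{equation}\label{inner}
\begin{split}
e^{-2S}\int_{B'}e^{-2(n+1)v_T}\,dV
&\ge\big(1-O(e^{-T})\big)\,\kappa_n\,e^{-2S-2(n+1)E(\psi-T)}\\
&\ge\kappa_nr_\Omega(a)^{2n}-C/T .
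\end{split}
\end{equation}
Young's inequality gives $2n|u_T|^q\ge2(n+1)|v_T|-2S$. Also
$|B'|=O(e^{-nT})$. So $B'$ contributes at least
$\kappa_nr_\Omega(a)^{2n}-C/T$ to $J(u_T)$.

On the shell $\delta/4<|z-a|<\delta/2$ we have
$v_T\le\psi-T\le-\frac12\log2$. There $|u_T|^q\ge c\,S^{-1/n}$. The integrand
of $J$ is nonnegative everywhere, so
\begin{equation}\label{test}
J(u_T)\ge\kappa_nr_\Omega(a)^{2n}+c\,T^{-1/n}-C/T>\kappa_nr_\Omega(a)^{2n}
\end{equation}
for all large $T$, because $n\ge2$.

Now take points $a_j$ with $r_\Omega(a_j)\to\sup r_\Omega$. By \eqref{test}
there are $u_j\in\B$ with $\|u_j\|_1\le1/j$ and
$J(u_j)>\kappa_nr_\Omega(a_j)^{2n}$. Theorem~\ref{main1}, applied to this
sequence, produces a point of $\Omega$ where $r_\Omega$ is maximal. The
equality in \eqref{gap} follows from this sequence and Theorem~\ref{main1}.
The strict inequality is \eqref{test} at a maximum point of $r_\Omega$.

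Let $u_k$ be a maximizing sequence. The set $\B$ is compact in $L^1$, because
$J$ is bounded on it and $I$ is lower semicontinuous. So we may assume that
$u_k\to u\in\B$. If $J(u)<\sup_\B J$, then Theorem~\ref{main1} gives
$\sup_\B J\le\kappa_n\max r_\Omega^{2n}$, contrary to \eqref{gap}. Hence $u$
is a maximizer.
\end{proof}

\begin{proof}[Proof of Corollary~\ref{mf}]
The lower bound for $\sup Q$ follows from \eqref{inner}. By approximation the
supremum can be taken over $\T$, and it is finite by
Corollary~\ref{mono}. Let $v_k\in\T$ be a maximizing sequence and put
$S_k=I(v_k)$. If $S_k$ has a bounded subsequence, then along it the functions
$e^{-2(n+1)v_k}$ are uniformly integrable, and any $L^1$ limit point of $v_k$
is a maximizer.

Suppose that $S_k\to\infty$. Put $u_k=S_k^{-1/(n+1)}v_k$; we may assume that
$u_k\to u$ in $L^1$. The measures $\mu_k$ have uniformly bounded mass and
density. So \eqref{QJ} with $S=S_k$ shows that for each $\eta\in(0,1)$,
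\begin{equation}\label{window}
\liminf\mu_k\big([(1-\eta)S_k,(1+\eta)S_k]\big)\ge(1-\eta)^{\frac1{n+1}}\sup Q .
\end{equation}
Hence $\liminf J(u_k)\ge J(u)+\sup Q$. Theorem~\ref{main1} gives
$\sup Q\le\kappa_nr_\Omega(a)^{2n}$ for the concentration point $a\in\Omega$.
So $a$ maximizes $r_\Omega$, and this case cannot occur when the inequality in
the corollary is strict.

Comparing \eqref{window} with \eqref{tight}, we see that $T_k/S_k\to1$.
Therefore $v_k\le(1-o(1))\,g_{a_k,T_k}$. Assume now that $\int\MA(v_k)\le1$.
Then $I(\max(v_k,-t))\le t$ by \eqref{layers}, so
$|\{v_k\le-t\}|\le Ce^{-2nt}$. Thus a subsequence converges in $L^1$ to a psh
function $v\le G_a$. For each $t$ we have
\[
\max(v,-t)\le g_{a,t},\qquad I(\max(v,-t))\le t=I(g_{a,t}).
\]
Strict monotonicity of $I$ gives $\max(v,-t)=g_{a,t}$. Hence $v=G_a$.
\end{proof}

\appendix
\section*{Appendix A. Energies and envelopes}
\setcounter{section}{1}\setcounter{equation}{0}\setcounter{theorem}{0}

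General references are \cite{BT,GZ}. Monge--Amp\`ere measures of locally
bounded psh functions do not charge pluripolar sets. If $\phi\le v$ are two
such functions, Demailly's inequality gives
\begin{equation}\label{contact}
\mathbf 1_{\{\phi=v\}}\MA(\phi)\le\MA(v).
\end{equation}

\emph{The local energy} \cite{Ce1,Ce2}. The class $\Eone$ consists of the
decreasing limits of sequences in $\T$ with bounded energy, and $I$ is
continuous along such sequences. If $u\in\Eone$ and $u\le w\le0$ with $w$ psh,
then $w\in\Eone$ and
\begin{equation}\label{Idiff}
I(u)-I(w)=\sum_{j=0}^n\int_\Omega(w-u)\,(dd^cu)^j\wedge(dd^cw)^{n-j}\ge0 .
\end{equation}
By the domination principle, $I(u)=I(w)$ only if $u=w$. If in addition
$u\in\T$ and $w$ is continuous, then $w\in\T$. The sublevel sets of $I$ are
closed in $L^1$. For $u\in\T$ and $m(s)=\MA(u)(\{u<-s\})$,
\begin{equation}\label{layers}
I(\max(u,-t))=\int_0^tm\,ds,\qquad
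\int_{\{u<-t\}}(-u-t)\MA(u)=\int_t^\infty m\,ds .
\end{equation}

\emph{Capacity.} Let $K$ be a compact subset of a bounded hyperconvex domain
$D$. Its relative extremal function $h$ is the regularized supremum of the
nonpositive psh functions in $D$ that are at most $-1$ on $K$. It equals $-1$
on $K$ outside a pluripolar set. The Bedford--Taylor capacity $\Capa(K,D)$
decreases as $D$ grows, and
\begin{equation}\label{cap}
\begin{gathered}
\Capa(K,D)=\int_D(-h)\MA(h),\\
\Capa\big(\{|\zeta_j|\le Re^{-t_j}\},\{|\zeta_j|<R\}\big)=\frac1{t_1\cdots t_n}.
\end{gathered}
\end{equation}

\emph{The Green function} \cite{De}. The function $e^{G_a(z)}$ is continuous
in $(z,a)\in\bar\Omega\times\Omega$. We have $g_{a,t}\in\T$,
$I(g_{a,t})=t$, and
\begin{equation}\label{green}
\log\frac{|z-a|}R\le G_a(z)\le\log\frac{|z-a|}{\dist(a,\partial\Omega)}.
\end{equation}
Since $G_a$ is maximal away from $a$, every nonpositive psh function $h$ in
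$\Omega$ satisfies
\begin{equation}\label{maximal}
h\le-1\text{ on }\{G_a\le-t\}\quad\Longrightarrow\quad h\le g_{a,t}/t .
\end{equation}

\emph{The global energy} \cite{BBo}. Let $\ell=\log^+|z|$. Let $\Lel$ be the
class of psh functions $\phi$ on $\C^n$ with $\phi-\ell$ bounded above, and
$\Lel^+$ the class with $\phi-\ell$ bounded. For $\phi\in\Lel^+$, $\MA(\phi)$
is a probability measure, and
\[
E(\phi)=\frac1{n+1}\sum_{j=0}^n\int(\phi-\ell)\,(dd^c\phi)^j\wedge(dd^c\ell)^{n-j}.
\]
The functional $E$ is increasing, $E(\phi+c)=E(\phi)+c$, and
\begin{gather}
E(\phi)-E(\psi)\le\int(\phi-\psi)\MA(\psi),\label{concave}\\
E\big(\phi((\cdot-a)/\eps)\big)=E(\phi)-q^{-1}\log\eps.\label{scale}
\end{gather}
Let $K$ be compact and not pluripolar, and let $f\in C(K)$. Then $P_Kf$
denotes the upper semicontinuous regularization of
$\sup\{\phi\in\Lel:\phi\le f\text{ on }K\}$. It belongs to $\Lel^+$, and it is
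at most $f$ on $K$ outside a pluripolar set and everywhere in the interior of
$K$. Its Monge--Amp\`ere measure is carried by $K\cap\{P_Kf=f\}$. We put
$V_K=P_K0$ and $\rho(K)=e^{-qE(V_K)}$, with $\rho=0$ for pluripolar sets. By
\cite{Ru,BBo} this is the normalized transfinite diameter, although the proofs
use only the formula.

The first inequality below is due to Ding and Tian \cite{DT} and the second to
Berman \cite[Corollary~2]{Be}. We recall how both follow from Berndtsson's
theorem \cite{Bern}. Let $\phi_0=\frac12\log(1+|z|^2)$ and $z_0=1$.

\begin{proposition}
For $\phi\in\Lel^+$,
\begin{gather}
\int_{\C^n}e^{-2(n+1)\phi}\,dV\le\kappa_n\,e^{-2(n+1)E(\phi)},\label{DT}\\
\det\Big(\int_{\C^n}z_i\bar z_j\,e^{-2(n+2)\phi}\,dV\Big)_{0\le i,j\le n}
\le C_n\,e^{-2(n+1)(n+2)E(\phi)}.\label{Gram}
\end{gather}
Equality holds in \eqref{DT} for $\phi=\phi_0((\cdot-a)/\eps)+c$.
\end{proposition}

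\begin{proof}
Let $p\in\{n+1,n+2\}$. The polynomials of degree at most $p-n-1$ are the
sections of $K_{\mathbb P^n}+\mathcal O(p)$. Let $N$ be the dimension of this
space, let $\Gamma(\phi)$ be the Gram determinant of a fixed basis in
$L^2(e^{-2p\phi}dV)$, and put $\Lambda(\phi)=-(2pN)^{-1}\log\Gamma(\phi)$.

Join $\phi_0$ to $\phi$ by the bounded weak geodesic $\phi_s$, $0\le s\le1$.
It is Lipschitz in $s$ for the uniform norm, and $E(\phi_s)$ is affine
\cite[\S2]{BB1}. By \cite{Bern} and regularization, $\Lambda(\phi_s)$ is
convex. By $SU(n+1)$-invariance, the normalized Bergman measure of $\phi_0$ is
$\MA(\phi_0)$. With \eqref{concave} this gives
\[
\Lambda(\phi_s)-\Lambda(\phi_0)=\int(\phi_s-\phi_0)\MA(\phi_0)+O(s^2)
\ge E(\phi_s)-E(\phi_0)-O(s^2).
\]
So the convex function $(\Lambda-E)(\phi_s)$ has its minimum at $s=0$. This
proves both inequalities. The constant in \eqref{DT} comes from
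\[
\int e^{-2(n+1)\phi_0}\,dV=\frac{\pi^n}{n!},\qquad
2(n+1)E(\phi_0)=1+\frac12+\dots+\frac1n .
\]
The equality cases follow from \eqref{scale}.
\end{proof}

Take $\phi=V_K$, which vanishes almost everywhere on $K$. The Gram determinant
of $1,z_1,\dots,z_n$ in $L^2(K)$ is $|K|^{n+1}\det\Sigma$, where $\Sigma$ is
the Hermitian covariance matrix of normalized Lebesgue measure on $K$. Hence
\begin{gather}
|K|\le\kappa_n\,\rho(K)^{2n},\label{vol}\\
|K|^{n+1}\det\Sigma\le C_n\,\rho(K)^{2n(n+2)}.\label{cov}
\end{gather}

\section*{Appendix B. The functional $J$ as an integral over levels}
\setcounter{section}{2}\setcounter{equation}{0}\setcounter{theorem}{0}

Here we show that only one window of high levels, of bounded length, can
contribute appreciably to $J$. The counting of levels follows Adams
\cite{Ad}. A comparison of sublevel sets at different levels is also used in
\cite{DWWZ}.

Let $u\in\T\cap\B$ and $C_0=\kappa_n\rho(\bar\Omega)^{2n}$. Define $d(\tau)$
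and a measure $\mu$ on $(0,\infty)$ by
\[
|\{|u|^q\ge\tau\}|=C_0\,e^{-2n(\tau+d(\tau))},\qquad
d\mu=2nC_0\,e^{-2nd(\tau)}\,d\tau .
\]
By the layer cake formula, $J(u)=\mu((0,\infty))$. Similarly, for $S>0$ and
$v=S^{1/(n+1)}u$,
\begin{equation}\label{QJ}
e^{-2S}\int_\Omega e^{-2(n+1)v}\,dV=e^{-2S}|\Omega|
+\int_0^\infty\Big(\frac S\tau\Big)^{\frac1{n+1}}e^{-2S\gamma(\tau/S)}\,d\mu(\tau),
\end{equation}
where $\gamma(x)=1+nx-(n+1)x^{1/q}$. The function $\gamma$ is strictly convex,
and $\gamma(1)=\gamma'(1)=0$.

Let $0<t_1\le t_2$ and $A=I(\max(u,-t_1))\le1$. Apply \eqref{decay} first to
$\max(u,-t_1)$ on $\bar\Omega$, and then to $u+t_1$ on $\{u\le-t_1\}$. By
\eqref{layers} and \eqref{vol},
\begin{equation}\label{two}
\frac{t_1^q}{A^{1/n}}+\frac{(t_2-t_1)^q}{(1-A)^{1/n}}\le t_2^q+d(t_2^q).
\end{equation}
The second term is omitted when $t_1=t_2$. In particular $d\ge0$.

\begin{proposition}\label{levels}
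Let $C_1=2^{n+3}n$ and $M\ge1$. If $\tau_1<\tau_2$ and
$d(\tau_1),d(\tau_2)\le M$, then $\min(\tau_1,\tau_2-\tau_1)\le C_1M$.
Consequently there is $C_2=C_2(\Omega)$ such that
\begin{equation}\label{tail}
J(u)\le C_2,\qquad \mu(\{d>M\})\le C_2\,e^{-M}.
\end{equation}
\end{proposition}

\begin{proof}
Put $t_i=\tau_i^{1/q}$ and $x=\tau_2-\tau_1$. We may assume that $x\ge M$.
Inequality \eqref{two} at the single level $t_1$ gives
$A\ge(1+M/\tau_1)^{-n}\ge1-nM/\tau_1$. The same inequality at the two levels
then gives
\[
(t_2-t_1)^{n+1}\le(1-A)(x+M)^n\le2^nnM\,x^n/\tau_1 .
\]
By concavity of $\tau\mapsto\tau^{1/q}$,
\[
(t_2-t_1)^{n+1}\ge q^{-(n+1)}x^{n+1}/\tau_2\ge x^{n+1}/(4\tau_2).
\]
Hence $x\tau_1/(x+\tau_1)\le2^{n+2}nM$, which proves the first assertion.

It follows that $\{d\le M\}$ has length at most $2C_1M$. Summing over the sets
$\{d\le1\}$ and $\{M+j<d\le M+j+1\}$, $j\ge0$, gives \eqref{tail}.
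\end{proof}

By monotone convergence, the bound $J\le C_2$ extends to all of $\B$.

\end{document}
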